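\documentclass[aps,prd,12pt,tightenlines,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\def\R{\mathbb{R}}
\def\d{\partial}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\scri{\mathscr{I}^+}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\Ocal#1{\mathcal{O}\left(#1\right)}

\begin{document}

\title{Nonlinear tails in vacuum gravity: \\ exact decay rates without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the late-time tails of dispersive solutions of the Einstein vacuum equations whose
data are Kerr outside a compact set, assuming neither symmetry nor smallness. Generically, a
multipole $\ell\geq3$ of the curvature decays exactly like $\tau^{-2\ell-2}$ for every observer,
so Price's law fails. Every finite late-time expansion with vanishing Newman--Penrose constants is
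attained, and the tail of a small wave begins at third order in its amplitude.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Einstein vacuum equations
\begin{equation}\label{einstein}
  \mathrm{Ric}(g)=0
\end{equation}
for smooth initial data on $\R^3$ which coincide outside a compact set with the Boyer--Lindquist
data of a Kerr metric of mass $M>0$ and angular momentum $M\vec a$. This replaces compact support,
which the positive mass theorem forbids. We call the data \emph{dispersive} if their future
development has a smooth conformal completion $\hat g=\Omega^2g$ with a \emph{regular timelike
infinity}. This means that null infinity $\scri$, continuing that of the Kerr end, is the past
light cone of a nondegenerate critical point $i^+$ of $\Omega$, and that the completed future of a
hyperboloidal slice is compact. Such solutions exist near Minkowski space \cite{F86,Corvino,CD02}
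and form an open set. We do not assume that they are small.

An \emph{observer} is a timelike geodesic which reaches $i^+$ in a timelike direction, with a
proper time $\tau$ and a parallel orthonormal frame $e_0=d/d\tau,e_1,e_2,e_3$. We are interested in
the behaviour as $\tau\to\infty$ of the tidal multipoles (cf.\ \cite{TH}) of the Weyl tensor $W$,
\begin{equation}\label{Q}
  Q_\ell(\tau)=\mathrm{STF}\;\nabla_{i_3}\cdots\nabla_{i_\ell}(W+i\,{}^*W)_{i_10i_20}\,,
  \qquad \ell\geq2 .
\end{equation}
Here STF is the symmetric trace-free part in the spatial frame indices. The real and imaginary
parts of $Q_\ell$ are the electric and magnetic multipoles. Their definition involves no coordinates.

Price's law \cite{Price} assigns the decay rate $\tau^{-2\ell-3}$ to the multipole $\ell$. For
linear fields on stationary black holes sharp results of this kind are now available, see
\cite{Hintz,AAG,MZ}. Tails occur also when no black hole forms \cite{GPP}, and they are then a
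nonlinear effect. For small spherical solutions of semilinear equations, Szpak, Bizo\'n, Chmaj and
Rostworowski \cite{SBCR} proved that the first nontrivial order of perturbation theory gives the
true tail. Calculations in spherical models \cite{BCRZ,BR} then showed that a time-dependent mass
changes Price's exponent to $2\ell+2$. For wave equations on dynamical backgrounds this effect was
established by Luk and Oh \cite{LO} and by Gajic and Kehrberger \cite{GK}.

Less is known about equation (\ref{einstein}) itself. The $\tau^{-6}$ term of the curvature is
given by the Newman--Penrose constants \cite{NP,FS,FK}, which vanish for a Kerr end \cite{Bai}. The
higher coefficients are free data for formal solutions at $i^+$ \cite{F13}, but this does not tell
which of them arise from localized Cauchy data. The closest work is that of Rostworowski
\cite{R26}, see also \cite{R26b}, on small twist-free axisymmetric waves. He showed that
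second-order tails cancel for seeds with $\ell=2,4$, and expected the same for all seeds. He also
derived the bound $t^{-2\ell-2}$ within perturbation theory and found a third-order tail numerically.

We prove the following results.
\begin{itemize}
\item Every dispersive solution has an expansion
$Q_\ell\sim\sum_{k\geq\ell-2}A_{\ell,k}\,\tau^{-\ell-k-4}$ with $A_{2,0}=0$ (theorem~\ref{Th:exp}).
\item For every small wave all the coefficients vanish at first and second order
(theorem~\ref{Th:pert}).
\item The relation $A_{2,0}=0$ is the only one. Any finite number of the other coefficients can be
prescribed at will (theorem~\ref{Th:onto}).
\item For each $\ell_0$ there is an open and dense set of dispersive data on which
\begin{equation}
  Q_\ell(\tau)=A_{\ell,\ell-2}\,\tau^{-2\ell-2}+\Ocal{\tau^{-2\ell-3}},\qquad A_{\ell,\ell-2}\neq0,
  \qquad 3\leq\ell\leq\ell_0,
\end{equation}
for \emph{every} observer (theorem~\ref{Th:generic}).
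\end{itemize}
Boosts and translations mix multipoles, so a violation of Price's law for one observer could be due
to a bad choice of frame. The last statement excludes this. Our results concern finitely many
coefficients at a time, and they do not cover solutions which form black holes.

As in \cite{SBCR}, we identify the first order of perturbation theory which carries a tail. Symmetry
replaces most of the calculation. The second order is excluded by a helicity count in the spirit of
Weinberg and Witten \cite{WW}. At third order we compute a single coefficient as a flux through
$\scri$, following the principle of \cite{LO}. We do this in Isaacson's high-frequency limit
\cite{Isaacson}, where the mechanism of \cite{BR} appears. Poincar\'e covariance then controls all
the other coefficients. We show that each of them is a cubic form of infinite rank, in a sense
borrowed from the theory of forms in many variables \cite{Birch,DL}. This property survives the
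imposition of finitely many constraints, which allows us to use it in the nearly flat late-time
region of a large solution.

The analysis rests on two known results.

\medskip\noindent\textbf{(A) Stability of regular timelike infinity} (Friedrich \cite{F86}).
\emph{Let $S$ be a hyperboloidal slice of a vacuum solution with regular $i^+$. Smooth
hyperboloidal vacuum data whose conformal data are sufficiently close in $C^\infty(\bar S)$ to those
of this solution also develop a smooth $\scri$ and a regular $i^+$.}

\medskip
The solution is obtained by extending the data across $\d S$ and solving a symmetric hyperbolic
system on a compact set. We take its gauge source functions from the background. The constraints
propagate by a linear homogeneous system, and $i^+$ is the critical point of $\Omega$. Three
consequences of this construction will be used. The jets of the solution at $i^+$ depend smoothly on
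the data. They extend to smooth functions of data which violate the constraints. If a family of data
satisfies the constraints modulo $\eps^{n}$, then all field equations hold modulo $\eps^{n}$, up to
and including $\scri$ and $i^+$.

\medskip\noindent\textbf{(B) Localized solution of the constraints} (Corvino and Schoen \cite{CS},
Chru\'sciel and Delay \cite{CD03}). \emph{Let $\Phi$ be the constraint map and let $D_0$ be smooth
vacuum data on a closed ball $\bar B$. Let $\zeta_a\in C_c^\infty(B)$ be dual to a basis of the
Killing initial data of $D_0$, that is, of the kernel of $\Phi'(D_0)^*$. Suppose that $D$ is close to
$D_0$, $f$ is small, and $\Phi(D)-f$ is supported in a fixed compact subset of $B$. Then there is a
small smooth correction $\delta D$, supported in $\bar B$, with}
\begin{equation}\label{glue}
  \Phi(D+\delta D)=f+\Theta^a\zeta_a
\end{equation}
\emph{for some numbers $\Theta^a$. It vanishes if $\Phi(D)-f$ is already a combination of the
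$\zeta_a$.}

\medskip
The correction and the \emph{obstruction} $\Theta$ are given by the implicit function theorem and
depend smoothly on parameters. For flat $D_0$ we have $\Theta\in\R^{10}$.

We proceed in three steps. We first derive the expansion at $i^+$. Next, we study small data and
construct solutions with prescribed tails. Finally, we treat large data and obtain the generic
decay rates. Auxiliary lemmas are proved in the appendix.

\subsection*{Notation}

The Minkowski metric $\eta$ has signature $(-+++)$, and $x=(t,\vec x)$, $r=|\vec x|$. The inversion
$x=y/y^2$ maps the interior of the past cone of $y=0$ onto $\{t>r\}$. In the coordinates $y$
Minkowski space is described by $\hat g=\eta$, $\Omega=-y^2$, and $\{y^0=-1\}$ is a hyperboloid.

We denote by $\cD$ the set of dispersive data. A subset is open if, for every $\rho$, its
intersection with the data which are Kerr for $r\geq\rho$ is open for the $C^\infty$ topology on
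$\{r\leq\rho+1\}$.

Let $V_k$ be the space of spinors with $k+4$ symmetric unprimed and $k$ symmetric primed indices.
As real representations of the Lorentz group the $V_k$ are irreducible and pairwise inequivalent.
Under rotations, $V_k$ contains one complex STF tensor of each rank $2,\dots,k+2$. We call the rank
of an STF tensor its spin. The elements of $V_k$ are the solutions of the spin-2 equation which are
homogeneous polynomials of degree $k$ in $y$. By inversion we identify them with linearized Weyl
fields on $\{t>r\}$, homogeneous of degree $-k-6$. We put
\begin{equation}
  \cT_N=V_1\oplus\dots\oplus V_N,\qquad d=\dim_\R\cT_N .
\end{equation}
Translations are generated by $\d/\d x^\mu:V_k\to V_{k+1}$, so the Poincar\'e group acts on $\cT_N$
if terms with $k>N$ are dropped. The derivatives of elements of $V_k$ span a nonzero invariant
subspace, hence
\begin{equation}\label{ladder}
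  \textstyle\sum_\mu\d_\mu V_k=V_{k+1}.
\end{equation}

A homogeneous polynomial on a real vector space has \emph{finite rank} if there is a number $p$ such
that every finite-dimensional subspace contains a subspace of codimension at most $p$ on which the
polynomial vanishes. The forms of finite rank and given degree make up a vector space. It contains
all forms with a linear factor.

\section{Expansion at timelike infinity}

Choose a normal gauge at $i^+$ as in lemma~\ref{lemma:normal}. Let $\psi_k\in V_k$ be the totally
symmetrized $k$-th derivative at $i^+$ of the rescaled Weyl spinor. The spinor $\psi_0$ consists of
the Newman--Penrose constants, which are conserved along $\scri$ \cite{NP,FS,FK} and vanish for Kerr
\cite{Bai}. Thus $\psi_0=0$ for dispersive data. We call $\psi=(\psi_1,\dots,\psi_N)\in\cT_N$ the
\emph{tail} of the solution in this gauge.

By lemma~\ref{lemma:normal}, in the coordinates $x=y/y^2$ and on closed subcones of $\{t>r\}$ we have
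\begin{equation}\label{gexp}
  g\sim\eta+\sum_{w\geq4}g_w(x),
\end{equation}
and the expansion may be differentiated. Here $g_w$ is homogeneous of degree $-w$ in $x$. It is an
equivariant polynomial of weight $w$ in the $\psi_k$, where $\psi_k$ has weight $k+4$. The
Christoffel symbols are $\Ocal{t^{-5}}$. Integrating the equations of parallel transport from
$\tau=\infty$, we see that an observer has a limiting frame $e$ and satisfies
$x(\tau)=a+\tau e_0+\Ocal{\tau^{-3}}$, and that every $(a,e)$ belongs to exactly one observer.

\begin{Theorem}\label{Th:exp}
For dispersive data and any observer we have
\begin{equation}\label{Qexp}
  Q_\ell(\tau)\sim\sum_{k\geq\ell-2}A_{\ell,k}\,\tau^{-\ell-k-4},\qquad A_{2,0}=0 .
\end{equation}
The coefficients with $k\leq N$ are polynomials in $(\psi,a,e)$. For fixed $(a,e)$ the map
\begin{equation}\label{psitoA}
  \psi\mapsto(A_{\ell,k})_{1\leq k\leq N,\;2\leq\ell\leq k+2}
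\end{equation}
is a bijection, with polynomial inverse, from $\cT_N$ onto all such arrays of complex STF tensors.
\end{Theorem}

\begin{proof}
Insert (\ref{gexp}) into the transport equations and integrate term by term from infinity. All
integrals converge, so there are no logarithms. Give $a$ weight one and take components in the frame
$e$. The coefficient of $\tau^{-\ell-w}$ in $Q_\ell$ is then a rotation-equivariant polynomial of
weight $w$ in $a$ and the $\psi_k$, and each of its monomials contains some $\psi_k$ or
$\bar\psi_k$. The spins in $a$ are at most its weight, and those in $\psi_k$ are at most its weight
minus two. Hence the coefficient vanishes unless $\ell\leq w-2$. With $w=k+4$ this is (\ref{Qexp}).
The coefficient $A_{2,0}$ is linear in $\psi_0=0$.

By weight, $(A_{\ell,k})_{2\leq\ell\leq k+2}$ is a linear function of $\psi_k$ plus a polynomial in
$a$ and the $\psi_j$ with $j<k$. The linear function gives the multipoles of the linearized field
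$\psi_k$ along the ray $\tau e_0$. It remains to show that it is injective, since the dimensions
agree. The tensor $\mathcal F_{ij}=(W+i\,{}^*W)_{i0j0}$ of a linearized field obeys
$\mathrm{div}\,\mathcal F=0$ and $\mathrm{curl}\,\mathcal F=\pm i\d_t\mathcal F$. Our field is
analytic, so if it is nonzero it has a lowest nonzero Taylor term in $\vec x$ along the ray. This
term has no divergence and no curl. Its coefficient is therefore an STF tensor, which is one of the
$Q_\ell$.
\end{proof}

\section{Small data}

\subsection{Perturbation series}

A field on Minkowski space is \emph{spatially compact} if it vanishes for $r\geq\rho+|t|$, for some
$\rho$. Let $\cH$ be the space of smooth spatially compact solutions of the linearized equations,
modulo those with zero curvature. The latter are of the form $\mathcal L_\xi\eta$ with spatially
compact $\xi$. We call the elements of $\cH$ \emph{waves}.

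We write the Kerr metrics in the outgoing Kerr--Schild form $\eta+K_q$. They are labelled by their
Poincar\'e charges $q\in\R^{10}$, which are arbitrary as long as the momentum is future timelike.
For fixed velocity, centre and $\vec a$, the tensor $K_q$ is proportional to the mass. So it is
homogeneous of degree one in $q$ and solves the linearized equations. The flat conformal factor
compactifies these metrics at $\scri$, smoothly in the parameters and down to zero mass.

Let $\cE$ be the linear span of all the fields $\d K_q/\d q^a$. It contains the $K_q$ and is
invariant under Poincar\'e transformations and dilations. Differentiating $\d_vK_q=0$, where $v$ is
the four-velocity, we see that $\d K_q/\d q^a$ is annihilated by $\d_v^2$. A field \emph{has end}
$K\in\cE$ if it equals $K$ outside a spatially compact set. The \emph{standard end} with charges
$q\in\R^{10}$ is
\begin{equation}
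  K^0_q=q^a\,\frac{\d K}{\d q^a}\Big|_{q_0},
\end{equation}
where $q_0$ describes a unit mass without spin at rest at the origin. It is linear in $q$ and
contains only the spins $0$ and $1$.

We consider perturbation series
\begin{equation}\label{series}
  g=\eta+\eps h+\eps^2h_2+\eps^3h_3,\qquad \mathrm{Ric}(g)=\Ocal{\eps^4},
\end{equation}
where $h$ is a wave and $h_2,h_3$ have ends in $\cE$. The fields $h_2,h_3$ solve linear equations
with spatially compact sources. By the linearization of (B), the only condition for solvability with
a given end is that the end carries the ten charges of the source. So every wave has such a series,
and we may choose standard ends. The charges of $h_2$ define a Poincar\'e-equivariant quadratic map
$P:\cH\to\R^{10}$. Its energy component is positive definite in every Lorentz frame \cite{BD}.

By (A), applied on a hyperboloid which meets $\scri$ inside the ends, the series has Taylor
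coefficients $\psi_k=\sum_{n\leq3}\eps^n\psi_k^{(n)}$ at $i^+$. Suppose that $\psi_k^{(m)}=0$ for all
$k$ and all $m<n$. Then $\sum_k\psi_k^{(n)}$ is a formal linearized Weyl field. By the proof of
theorem~\ref{Th:exp}, it is determined by the multipoles (\ref{Q}) at order $\eps^n$. It is therefore
independent of the gauge and of the hyperboloid, and it transforms covariantly under Poincar\'e
transformations and dilations.

\begin{Theorem}\label{Th:pert}
For every series (\ref{series}) we have $\psi_k^{(1)}=\psi_k^{(2)}=0$ for all $k$. If $K$ is the end
of $h_2$, the third-order tail is
\begin{equation}\label{third}
  \psi^{(3)}=T(h)+R\big(h,K-K^0_{P(h)}\big),
\end{equation}
where $T:\cH\to\cT_N$ is a homogeneous cubic map and $R$ is bilinear. For every Poincar\'e
transformation $\pi$ there are ten linear maps $L_a:\cH\to\cT_N$ with
\begin{equation}\label{cov}
  \pi T(h)=T(\pi h)+P^a(h)L_a(h).
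\end{equation}
\end{Theorem}

\begin{proof}
We first show that a global linearized solution with an end in $\cE$ has no tail. A product of
operators $\d_v^2$ with timelike $v$ makes its curvature spatially compact. By Huygens' principle
the result vanishes near $i^+$. Each $\d_v$ is injective on $V_k$, because the fields in $V_k$ decay
in timelike directions. So all terms of the expansion vanish. In particular $\psi^{(1)}=0$.

By the smoothness in (A) there are multilinear maps $\Psi_j$ with
\begin{equation}\label{taylor}
  \psi^{(2)}=\Psi_1(h_2)+\Psi_2(h,h),\qquad
  \psi^{(3)}=\Psi_1(h_3)+2\Psi_2(h,h_2)+\Psi_3(h,h,h).
\end{equation}
We have just shown that $\Psi_1$ vanishes on linearized solutions. Hence $\psi^{(2)}$ is a quadratic
function of $h$ alone, continuous for fixed support. Suppose it is not zero, and let $k$ be the least
index with $\psi_k^{(2)}\not\equiv0$. This component is Lorentz equivariant. It is translation
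invariant, because translations raise $k$. It is multiplied by $\Lambda^{k+4}$ when $h(x)$ is
replaced by $h(x/\Lambda)$. By lemma~\ref{lemma:helicity} it vanishes, a contradiction.

In the same way, $\psi^{(3)}$ does not depend on the choice of $h_3$. Let us add to $h_2$ a linearized
solution $h'$, and to $h_3$ a solution for the additional source, which is bilinear in $(h,h')$. By
(\ref{taylor}), the change of $\psi^{(3)}$ is bilinear in $(h,h')$. If $h'$ is spatially compact,
this change is the polarization of $\psi^{(2)}$, so it is zero. Hence it depends only on $h$ and on
the end of $h'$. This gives (\ref{third}), with $T$ the tail for standard ends. On a
finite-dimensional space of waves we can choose $h_2$ quadratic and $h_3$ cubic in $h$, so $T$ is cubic.

For standard ends we also have $\psi_0^{(3)}=0$. Indeed, the Newman--Penrose conservation law holds
order by order, and these ends have no part of spin $2$. Finally, apply $\pi$ to a series with
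standard ends. By (\ref{third}),
\[
  \pi T(h)=T(\pi h)+R\big(\pi h,\pi K^0_{q}-K^0_{\pi q}\big),\qquad q=P(h),
\]
which is of the form (\ref{cov}).
\end{proof}

\subsection{The third-order tail}

\begin{Theorem}\label{Th:rank}
For every nonzero $\la\in\cT_N^*$ the cubic form $\la T$ has infinite rank. For every nonzero
$\mu\in(\R^{10})^*$ the quadratic form $\mu P$ has infinite rank.
\end{Theorem}

\begin{proof}
The $\mu$ for which $\mu P$ has finite rank form an ideal in the Poincar\'e algebra. A nonzero ideal
contains the time translation. The energy is positive definite, so the ideal is zero.

By (\ref{cov}), the $\la$ for which $\la T$ has finite rank form a Poincar\'e-invariant subspace. Its
annihilator in $\cT_N$ is a sum of some of the $V_k$. By (\ref{ladder}) it is all of $\cT_N$ as soon
as it contains $V_1$. If it does not contain $V_1$, then $\la T$ has finite rank for all
$\la\in V_1^*$. So it suffices to find one $\la_*\in V_1^*$ for which the rank is infinite.

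\emph{Step 1: a flux formula.} We put a series with standard ends into the Bondi form of
lemma~\ref{lemma:bondi}. By theorem~\ref{Th:pert} and lemma~\ref{lemma:normal}, at orders $\eps$ and
$\eps^2$ the perturbations of $\hat g$ and $\Omega$ in normal gauge vanish to infinite order at
$i^+$. At these two orders we construct the Bondi coordinates by integrating along the generators of
$\scri$ from $u=\infty$. All Bondi coefficients of order $\eps$ and $\eps^2$ then decay faster than
any power of $u$.

Fix an electric tensor harmonic $Y_{AB}$ with $\ell=3$ and unit $L^2$ norm, and put
\begin{equation}
  \cN(u)=\oint_{S^2}Y^{AB}E_{5\,AB}.
\end{equation}
In the linearized theory $E_5$ is a constant multiple of the $r^{-7}$ coefficient of the Weyl
component $r^{-2}W_{rArB}$. For a field in $V_k$ it is proportional to $u^{1-k}$, by homogeneity.
Nonlinear contributions to $E_5^{(3)}$ decay rapidly. Therefore
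\begin{equation}
  \cN^{(2)}(\infty)=0,\qquad \cN^{(3)}(\infty)=\la_*T(h)
\end{equation}
for a fixed $\la_*\in V_1^*$.

For each tensor harmonic $Y_\ell$ of either parity and each $I\in C_c^\infty(\R)$ there is a wave with
shear $\d_u^\ell I(u)\,Y_\ell$. It is the usual regular multipole solution
\begin{equation}
  h_{\mu\nu}=w^{i_3\dots i_\ell}_{\mu\alpha\nu\beta}\,\d^\alpha\d^\beta\d_{i_3}\cdots\d_{i_\ell}
  \frac{I(t-r)-I(t+r)}{r},
\end{equation}
where $w$ is a constant Weyl tensor whose electric or magnetic part is STF in all $\ell$ indices. Let
$\cH_*$ be the span of those waves for which $I\in\d_u^8C_c^\infty$.

For $h\in\cH_*$ the first-order Bondi metric vanishes at early $u$. There the first-order change to
Bondi coordinates is a Killing field $\xi$. Up to linear gauge, the second-order metric is a standard
end, and the third-order metric is a standard end plus $\mathcal L_\xi$ of another. These contain
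only spins $\leq2$. Hence $\cN^{(2)}=\cN^{(3)}=0$ at early $u$.

Write $X=(C,m,J,E_3,E_4)$. By lemma~\ref{lemma:bondi} the derivative of $\cN$ has no linear part,
\begin{equation}
  \dot\cN=n_2(X,X)+n_3(X,X,X)+\dots
\end{equation}
The only $u$-derivative in the symmetric forms $n_j$ is $\dot C$, which occurs at most once in each
monomial. Integrating the evolution equations from $u=\infty$ gives
\begin{equation}
  X^{(1)}=X_{\rm lin}[C^{(1)}],\qquad X^{(2)}=X_{\rm lin}[C^{(2)}]+X_{\rm quad}(h,h).
\end{equation}
Here $X_{\rm lin}$ involves angular derivatives and at most three integrations in $u$, and
$X_{\rm quad}$ has zero shear. For $h\in\cH_*$ the field $X^{(1)}$ has compact support.

\emph{Step 2: the second-order shear drops out.} Since $\cN^{(2)}$ vanishes at both ends of $\scri$,
\begin{equation}\label{n2}
  \int n_2\big(X_{\rm lin}[C],X_{\rm lin}[C']\big)\,du=0
\end{equation}
for the shears $C,C'$ of any two waves in $\cH_*$. After integration by parts, the left-hand side is
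the pairing of $C'$ with a smooth compactly supported tensor built from $C$. By (\ref{n2}), each
harmonic component of this tensor is a polynomial in $u$, hence zero. So (\ref{n2}) holds for every
smooth $C'$ which decays rapidly as $u\to\infty$, in particular for $C^{(2)}$. We obtain
\begin{equation}\label{flux}
  \la_*T(h)=\int\Big[2n_2\big(X^{(1)},X_{\rm quad}(h,h)\big)+n_3\big(X^{(1)},X^{(1)},X^{(1)}\big)\Big]du,
  \qquad h\in\cH_* .
\end{equation}

\emph{Step 3: high frequencies.} Let $Y_1,\dots,Y_5$ be an orthonormal basis of the electric tensor
harmonics with $\ell=2$, rescaled so that $\sum_j|Y_j|^2\equiv1$. For $\alpha\in C_c^\infty(\R)$ let
$h_j\in\cH_*$ have the shear
\begin{equation}
  C_j=\omega^{-9}\,\d_u^8\big(\alpha\sin\omega u\big)\,Y_j .
\end{equation}
Then $X_j^{(1)}=\Ocal{\omega^{-1}}$ and $\dot C_j=\alpha\cos(\omega u)Y_j+\Ocal{\omega^{-1}}$. Let
$h'\in\cH_*$ be an octupole wave independent of $\omega$. By lemma~\ref{lemma:bondi} we can normalize
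it so that $E_4=IY$ and $E_3=\frac23\dot IY$, with $I\in\d_u^8C_c^\infty$.

Consider the part of (\ref{flux}) which is quadratic in $h_j$ and linear in $h'$, and let
$\omega\to\infty$. All integrands are supported in a fixed interval. The term $n_3$ tends to zero,
because at most one of the two oscillating factors is $\dot C_j$. Also $X_{\rm quad}(h_j,h')\to0$
uniformly, since its sources are either $\Ocal{\omega^{-1}}$ or rapidly oscillating. The only source
of $X_{\rm quad}(h_j,h_j)$ which does not tend to zero is $-\frac18|\dot C_j|^2$, in the equation for
$m$. Thus the mass aspect of $\sum_jX_{\rm quad}(h_j,h_j)$ tends to
\begin{equation}
  M(u)=\frac1{16}\int_u^\infty\alpha^2\,du' .
\end{equation}
This is constant on the sphere, so the other components tend to zero. By (\ref{E5}) we get, for the
symmetric trilinear form of $\la_*T$,
\begin{equation}\label{limit}
  \lim_{\omega\to\infty}3\sum_{j=1}^5\la_*T(h_j,h_j,h')
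  =\frac94\int M\cdot\frac23\dot I\,du=\frac3{32}\int\alpha^2I\,du .
\end{equation}

\emph{Step 4: the rank.} Take nonzero $\alpha_1,\dots,\alpha_n\in C_c^\infty$ with disjoint supports.
Let $I_i$ be the multiple of $\d_u^8(\alpha_i^2)$ with $\int\alpha_i^2I_i=1$. For
$\alpha=\sum b_i\alpha_i$ and $I=\sum c_iI_i$ the last integral in (\ref{limit}) is $\sum b_i^2c_i$.

Suppose that $\la_*T$ has finite rank, with bound $p$. For each $\omega$ the sum in (\ref{limit})
vanishes when $b$ lies in some subspace of codimension at most $5p$ and $c$ in some subspace of
codimension at most $p$. By compactness of the Grassmannians the same is true of $\sum b_i^2c_i$. The
first subspace projects onto some $n-5p$ of the coordinates. So the vectors $(b_i^2)$ span a space of
dimension at least $n-5p$, which is orthogonal to the second subspace. This gives $n\leq6p$, while
$n$ is arbitrary.
\end{proof}

Together with lemma~\ref{lemma:uniform}, this provides for every $p$ a finite-dimensional space
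$Z\subset\cH$ such that
\begin{equation}\label{Z}
\begin{gathered}
  \text{no $\la T$ with $\la\neq0$ and no $\mu P$ with $\mu\neq0$}\\
  \text{vanishes on a subspace of $Z$ of codimension at most $p$.}
\end{gathered}
\end{equation}
By (\ref{cov}), translating $Z$ lowers $p$ by at most ten. We choose representatives $h(z)$ linearly
in $z\in Z$ and translate them far into the future. We may thus assume, in addition to (\ref{Z}),
that their data on the hyperboloid $S=\{y^0=-1\}$ are supported in a compact set.

\subsection{Prescribed tails}

\begin{Theorem}\label{Th:onto}
Let $N\geq1$, and let $A_{\ell,k}$ be arbitrary complex STF tensors of rank $\ell$, for
$1\leq k\leq N$ and $2\leq\ell\leq k+2$. Then there are dispersive data, with a Kerr end of positive
mass, and an observer for which these are the coefficients in (\ref{Qexp}).
\end{Theorem}

\begin{proof}
By theorem~\ref{Th:exp} it suffices to realize every $\psi\in\cT_N$. Take $Z$ as in (\ref{Z}) with
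$p=2d+21$. For $z\neq0$ the momentum in $P(z)$ is future timelike, so we can define
\begin{equation}
  G(z)=T(z)+R\big(z,K_{P(z)}-K^0_{P(z)}\big).
\end{equation}
By lemma~\ref{lemma:zero} there is $z_0\neq0$ such that $G(z_0)=0$ and $dG(z_0)$ is onto.

Let $(z,q)$ be close to $(z_0,P(z_0))$. Consider the data induced on $S$ by
$\eta+\eps h(z)+\eps^2\chi K_q$, where the cutoff $\chi$ vanishes near the singularity of $K_q$ and
equals one outside a compact part of $S$. Apply (B) with $f=0$ on a large ball. The obstruction is
\begin{equation}
  \Theta=\eps^2\big(P(z)-q\big)+\Ocal{\eps^3}.
\end{equation}
By the implicit function theorem it vanishes for a smooth $q=q(\eps,z)$ with $q(0,z)=P(z)$. We obtain
exact vacuum data on $S$ which are Kerr outside the ball. Inside the Kerr region we bend $S$ to the
past into a Boyer--Lindquist slice. By (A), the resulting Cauchy data are dispersive for small $\eps>0$.

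The expansion of this family in $\eps$ is a series (\ref{series}) in which $h_2$ has the end
$K_{P(z)}$. By theorem~\ref{Th:pert} the exact tail is
\begin{equation}
  \psi(\eps,z)=\eps^3G(z)+\Ocal{\eps^4},
\end{equation}
and $\eps^{-3}\psi$ is smooth in $(\eps,z)$. Hence for a small fixed $\eps$ the values of $\psi$ cover
a neighbourhood of zero. The rescaling $g\to\Lambda^2g$ multiplies $\psi_k$ by $\Lambda^{k+4}$, and
so produces all of $\cT_N$.
\end{proof}

In particular, for every integer $n\geq7$ there is a solution whose curvature decays along an
observer exactly like $\tau^{-n}$. Positivity of the mass does not force a tail of any given order.

\section{Large data}

\subsection{Perturbations at late times}

A large solution is nearly flat at late times, so we can add the waves of $Z$ there. The difficulty
is that their ten charges must be compensated far in the past, where we have no quantitative control
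of the solution. We absorb this effect into unknown Lagrange multipliers, and then remove the
multipliers by means of (\ref{Z}).

\begin{Theorem}\label{Th:dense}
Let $U\subset\cD$ be open and nonempty. If a real polynomial on $\cT_N$ vanishes on the tails of all
data in $U$, in all normal gauges, then it is zero.
\end{Theorem}

\begin{proof}
Suppose not, and let $F$ be a nonzero such polynomial of least degree. It is not constant, and its
derivatives have lower degree. So there are data in $U$ and a normal gauge for which $dF\neq0$ at the
tail. We fix them, and take $Z$ as in (\ref{Z}) with $p=d+30$. Let $B$ be a ball about the centre of
$S$, with compact closure, which contains the supports of the data of all $h(z)$.

\emph{Step 1: rescaling.} In the normal coordinates put
\begin{equation}
  \hat g^\delta_{\mu\nu}(y)=\hat g_{\mu\nu}(\delta y),\qquad
  \Omega^\delta(y)=\delta^{-2}\Omega(\delta y).
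\end{equation}
For $\delta>0$ this describes the metric $\delta^2g$, and $\{y^0=-1\}$ is a late hyperboloidal slice
$S_\delta$. The family is smooth down to $\delta=0$, where it is flat. The rescaling multiplies
$\psi_k$ by $\delta^{k+4}$. We write $F_\delta$ for $F$ in the rescaled variables.

Add the data of $h(z)$ to the data on $S_\delta$, and apply (B) on $B$ with flat $D_0$ and $f=0$. This
gives data with constraint $\Theta_\delta^a(z)\zeta_a$, which are unchanged outside $B$. Let
$\psi_\delta(z)\in\cT_N$ be the value on these data of the smooth extension of the tail provided by
(A). We choose the extension so that at $z=0$ it gives the tail in our fixed gauge. Both
$\Theta_\delta(z)$ and $\psi_\delta(z)$ are smooth in $(\delta,z)$ near $(0,0)$, and
$\Theta_\delta(0)=0$. We write $\Theta_\flat$ and $\psi_\flat$ for their values at $\delta=0$.

\emph{Step 2: the flat limit.} We claim that
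\begin{equation}\label{flat}
  \Theta_\flat(z)=P(z)+\Ocal{|z|^3},\qquad
  \psi_\flat(z)=T(z)+\nu(z)\,\Theta_\flat(z)+\Ocal{|z|^4}
\end{equation}
for a smooth matrix function $\nu$. To see this, add also a cut-off standard end $\chi K^0_q$ before
applying (B). We work modulo $|q|^2$, putting the exterior error of this size into $f$. The obstruction
becomes $\Theta_\flat(z)-(1+\Ocal{|z|})q$, and the extended tail becomes $\psi_\flat(z)$ plus a term
linear in $q$. The obstruction vanishes for $q=(1+\Ocal{|z|})\Theta_\flat(z)$, and then
$|q|^2=\Ocal{|z|^4}$. Along each ray in $Z$ we have obtained a series (\ref{series}) with standard
ends. Its second-order charges are $P$ and its tail is $T$. This proves (\ref{flat}).

\emph{Step 3: multipliers.} We claim that for each small $\delta>0$ there is a smooth
$\mu_\delta(z)\in(\R^{10})^*$ such that
\begin{equation}\label{mult}
  F_\delta\big(\psi_\delta(z)\big)=\mu_\delta(z)\,\Theta_\delta(z)
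\end{equation}
for $z$ near zero. No uniformity in $\delta$ is claimed or needed.

Choose a Cauchy surface $\Sigma$ in the past of $S_\delta$ which contains a neighbourhood of $\bar B$
in $S_\delta$ and agrees with the initial surface near infinity. We first deform the data on $\Sigma$
so that they still have a Kerr end and their constraint equals $w^a\zeta_a$, for small $w\in\R^{10}$.
For this we vary the parameters $(M,\vec a)$ of the end, interpolate in an annulus of the Kerr region,
and apply (B) with $f=w^a\zeta_a$ on a ball of $\Sigma$ containing $B$ and this annulus.

Killing initial data on that ball are determined by their restriction to the Kerr region. There they
are a combination of $\d_t$ and a rotation, with coefficients $b_0$ and $\vec b$. The derivative of
the corresponding obstruction with respect to $(M,\vec a)$ is a boundary integral. Up to normalization
it is the variation of the charge $b_0M-\vec b\cdot M\vec a$. As $M>0$, it vanishes identically only
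if $b_0=0$ and $\vec b=0$. The obstruction is therefore a submersion in $(M,\vec a)$, and we remove it
by the implicit function theorem.

The new data are vacuum outside a compact subset of $B$, and $S_\delta\setminus B$ lies in the domain
of dependence of the vacuum part. We evolve to it, using the explicit Kerr metric near spatial
infinity and the conformal equations along $\scri$. This gives a smooth family of hyperboloidal data
on $S_\delta$ with constraint $w^a\zeta_a$. We now add $h(z)$ and correct inside $B$ as in step 1. We
get smooth functions $\Theta_\delta(z,w)$ and $\psi_\delta(z,w)$, which reduce to the previous ones at
$w=0$, and $\Theta_\delta(0,w)=w$.

If $\Theta_\delta(z,w)=0$, the same change inside $B$ turns the data on $\Sigma$ into vacuum data with
a Kerr end. By Cauchy stability, for small $(z,w)$ they come from an element of $U$ once the rescaling
is undone. So $F_\delta(\psi_\delta)$ vanishes where $\Theta_\delta$ does. Since $(z,\Theta_\delta)$
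are local coordinates, $F_\delta(\psi_\delta)=\mu_\delta\Theta_\delta$ with smooth $\mu_\delta$.
Setting $w=0$ gives (\ref{mult}).

\emph{Step 4: the contradiction.} Let $Z_\delta\subset Z$ be the common kernel of the differentials of
$\psi_\delta$, $\Theta_\delta$ and $\mu_\delta$ at $z=0$. Its codimension is at most $d+20$. On
$Z_\delta$ these three functions differ from their values at zero by $\Ocal{|z|^2}$. Put
$\la_\delta=dF_\delta(\psi_\delta(0))\neq0$. Equation (\ref{mult}) gives
\begin{equation}
  \la_\delta\big(\psi_\delta(z)-\psi_\delta(0)\big)-\mu_\delta(0)\,\Theta_\delta(z)=\Ocal{|z|^4},
  \qquad z\in Z_\delta .
\end{equation}
This is a linear relation between the cubic Taylor polynomials of $\psi_\delta$ and $\Theta_\delta$,
which converge as $\delta\to0$. Normalize $(\la_\delta,\mu_\delta(0))$ to unit length and pass to a
subsequence. We obtain $(\la,\mu)\neq0$ and a subspace of codimension at most $d+20$ on which
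$\la\psi_\flat-\mu\Theta_\flat=\Ocal{|z|^4}$.

Ten more linear conditions remove the linear part of $\la\nu(z)$. By (\ref{flat}), on a subspace of
codimension at most $d+30$ we then have
\begin{equation}
  \la T(z)+\mu'\,\Theta_\flat(z)=\Ocal{|z|^4},\qquad \mu'=\la\nu(0)-\mu .
\end{equation}
The quadratic terms give $\mu'P=0$ there, so $\mu'=0$ by (\ref{Z}). The cubic terms then give
$\la T=0$ there, so $\la=0$ by (\ref{Z}). Hence also $\mu=0$, a contradiction.
\end{proof}

\subsection{Optimal decay estimate}

\begin{Theorem}\label{Th:generic}
For every $\ell_0\geq3$ there is an open and dense subset of $\cD$ on which every observer measures
\begin{equation}
  Q_\ell(\tau)=\frac{A_{\ell,\ell-2}}{\tau^{2\ell+2}}+\Ocal{\frac1{\tau^{2\ell+3}}}
  \quad(3\leq\ell\leq\ell_0),\qquad
  Q_2(\tau)=\frac{A_{2,1}}{\tau^{7}}+\Ocal{\frac1{\tau^{8}}},
\end{equation}
where the real and the imaginary part of each leading coefficient are nonzero tensors.
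\end{Theorem}

\begin{proof}
Take $N=\ell_0-2$. Call $\psi\in\cT_N$ exceptional if one of these real or imaginary parts vanishes
for some $(a,e)$. By theorem~\ref{Th:exp} the exceptional set is semialgebraic.

For fixed $(a,e)$ the vanishing of one such part defines, by (\ref{psitoA}), a submanifold of
codimension $2\ell+1$. The condition is unchanged by rotations of the frame and by shifts of $\tau$.
So it depends on six parameters of the observer, and $2\ell+1>6$ for $\ell\geq3$. For $\ell=2$ the
codimension is five. Since $\psi_0=0$, the coefficient $A_{2,1}$ does not involve $a$, and only three
parameters remain. In all cases the union over observers has positive codimension. Hence a nonzero
polynomial $F$ vanishes on the exceptional set.

Consider the data for which $F(\psi)\neq0$ in some normal gauge. They form an open set by (A) and a
dense set by theorem~\ref{Th:dense}. Their tails in that gauge are not exceptional, and (\ref{Qexp})
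gives the result.
\end{proof}

Thus the bounds of theorem~\ref{Th:exp} are optimal. The quadrupole is the only multipole which
generically obeys Price's law, and it does so because the Newman--Penrose constants are conserved.

\appendix*
\section{Lemmas}

The first lemma is a version of a result of Friedrich \cite{F13}, with the conformal normalization
familiar from \cite{LP}.

\begin{Lemma}\label{lemma:normal}
Near a regular $i^+$ the conformal factor can be chosen so that $\hat\nabla\hat\nabla\Omega=-2\hat g$
at $i^+$, and so that the Schouten tensor of $\hat g$ and all its totally symmetrized derivatives
vanish there. We call such a choice, with normal coordinates $y$, a normal gauge. In it the Taylor
coefficients of $\hat g-\eta$ of degree $w$, and of $\Omega+y^2$ of degree $w+2$, are universal
Lorentz-equivariant polynomials in the $\psi_k,\bar\psi_k$. They have weight $w$ and no constant term.
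\end{Lemma}

\begin{proof}
We drop the hats. Under $g\to e^{2f}g$ the Schouten tensor $L$ changes by $-\nabla\nabla f$ plus terms
of lower order. So its symmetrized derivatives can be removed one degree at a time, and Borel's lemma
gives $f$. The value of $f$ at $i^+$ normalizes the Hessian of $\Omega$.

Write the Weyl tensor as $\Omega\phi$. The conformal field equations \cite{F86} are
\begin{gather*}
  \nabla_a\nabla_b\Omega=-\Omega L_{ab}+sg_{ab},\qquad \nabla_as=-L_{ab}\nabla^b\Omega,\\
  \nabla_aL_{bc}-\nabla_bL_{ac}=\nabla_e\Omega\,\phi^e{}_{cab},\qquad \nabla_e\phi^e{}_{cab}=0,
\end{gather*}
with $\Omega=0$, $d\Omega=0$, $s=-2$ at $i^+$. Suppose that the derivatives of $\Omega,s,L,\phi$ of
order less than $n$ are known at $i^+$. Commutators in derivatives of order $n$ involve only these.
The first two equations give $\nabla^n\Omega$ and $\nabla^ns$. The third expresses $\nabla^nL$ by known
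terms and its symmetric part, which is zero. The last, written for spinors, expresses $\nabla^n\phi$
by known terms and $\psi_n$.

The derivatives of the curvature determine the Taylor series of the metric in normal coordinates. If
all $\psi_k$ vanish, the recursion gives the flat solution. The weights follow from the scaling
$g_{\mu\nu}(\delta y)$, $\delta^{-2}\Omega(\delta y)$, which multiplies $\psi_k$ by $\delta^{k+4}$.
\end{proof}

\begin{Lemma}\label{lemma:helicity}
Let $\mathcal B:\cH\times\cH\to V_k$ be bilinear, continuous for fixed support, translation invariant
and Lorentz equivariant. Suppose that it is multiplied by $\Lambda^{k+4}$ when both arguments are
dilated by $h(x)\to h(x/\Lambda)$. Then $\mathcal B=0$.
\end{Lemma}

\begin{proof}
Let $\Delta$ be the retarded minus the advanced Green's function, and put $\mathcal R=S^2\Lambda^2\R^4$.
For $\varphi\in C_c^\infty(\R^4;\mathcal R)$ let $h[\varphi]$ be the trace reversal of
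$\Delta*\d^\alpha\d^\beta\varphi_{\mu\alpha\nu\beta}$. Every wave $h$ is of this form. Indeed, let
$\chi(t)$ rise from $0$ to $1$ on a finite interval. The linearized Einstein tensor of $\chi h$ is
conserved and compactly supported, and its convolution with $\Delta$ reproduces $h$ up to gauge, trace
reversal and a constant. Two applications of the Poincar\'e lemma with compact supports write such a
tensor as $\d^\alpha\d^\beta\varphi_{\mu\alpha\nu\beta}$.

By the kernel theorem,
\begin{equation}
  \mathcal B\big(h[\varphi],h[\varphi']\big)=\iint b(x-x')\big(\varphi(x),\varphi'(x')\big)\,dx\,dx' .
\end{equation}
The distribution $b$ is equivariant and homogeneous of degree $k-4$, hence tempered. It satisfies
$\Box b=0$, because $h[\Box\varphi]=0$. Away from the origin its Fourier transform is therefore
$\beta(\xi)\delta(\xi^2)$, and $\beta$ is smooth on the cone by equivariance.

The curvature of $h[\varphi]$ is $\Delta*\sigma(\d)\varphi$ for a polynomial symbol $\sigma$. For null
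$\xi\neq0$ the image of $\sigma(\xi)$ is the two-dimensional space of plane-wave Weyl tensors. The null
rotations fixing $\xi$ act trivially on this space, and its helicities are $\pm2$. The rank of $\sigma$
on the cone is constant. By Cramer's rule, any vector in $\ker\sigma(\xi)$ is thus the value of a
polynomial $f$ with $\sigma f=0$ on the whole cone. For a scalar test function $\vartheta$, the wave
$h[f(-i\d)\vartheta]$ has no curvature and is zero in $\cH\otimes\mathbb C$. It follows that
$\beta(\xi)$ factors through $\sigma(\xi)$ in each argument.

Hence the image of $\beta(\xi)$ is fixed by null rotations and contains only the helicities $0,\pm4$.
The vectors in $V_k\otimes\mathbb C$ which are fixed by null rotations are spanned by
$o^{k+4}\bar o^k$ and its conjugate, where $\xi=\pm o\bar o$. These have helicities $\pm2$. So
$\beta=0$.

Thus $b$ is a homogeneous polynomial of degree $k-4$. If it is nonzero, then $k\geq4$, and $b$ is an
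equivariant map from $\mathcal R\otimes\mathcal R\otimes S^{k-4}\R^4$ onto $V_k$. The first space
contains only spins up to $2+2+(k-4)=k$, while $V_k$ contains the spin $k+2$. So $b=0$.
\end{proof}

Near a smooth $\scri$ a vacuum metric has the Bondi form \cite{MW,GN}
\begin{equation}
  g=-\frac Vr e^{2\beta}du^2-2e^{2\beta}du\,dr
  +r^2\gamma_{AB}(d\theta^A-U^Adu)(d\theta^B-U^Bdu),
\end{equation}
where $\gamma$ has the area form of the unit sphere and $V=r-2m+\Ocal{r^{-1}}$. The trace-free part of
$\gamma$ with respect to the round metric has the expansion $C/r+\sum_{n\geq3}E_nr^{-n}$, and $C$ is
called the shear. We denote by $J_A$ the integration constant in the $r^{-3}$ term of $U_A$, by $D_A$
the derivative on the unit sphere, and by a dot the derivative $\d_u$.

\begin{Lemma}\label{lemma:bondi}
We have $\dot m=\frac14D^AD^B\dot C_{AB}-\frac18|\dot C|^2$. Each of
$\dot J,\dot E_3,\dot E_4,\dot E_5$ is a polynomial in $C$, $\dot C$, the preceding members of the list
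$m,J,E_3,E_4$, and their angular derivatives, of degree at most one in $\dot C$. For an electric
harmonic with $\ell=3$, the linearized derivative of each of $J,E_3,E_4$ is a nonzero multiple of the
preceding coefficient, and $\dot E_4=\frac32E_3$. The linearization about a constant mass aspect $M$
gives, for $\ell=3$,
\begin{equation}\label{E5}
  \dot E_5=\tfrac94\,M E_3 .
\end{equation}
\end{Lemma}

\begin{proof}
The equations for $m$ and $J$ are the Bondi balance laws \cite{MW,GN}. The latter contains a nonzero
multiple of $D_Am$, a term linear in the magnetic part of $C$, and terms bilinear in $C$ and $\dot C$.
The hypersurface equations contain no $u$-derivatives, and determine $\beta,U,V$ from $\gamma,m,J$. The
remaining equation is linear in $\d_u\gamma$, with the leading term $r\d_r(r\d_u\gamma)$. Its expansion
in $1/r$ gives the stated structure.

Linearized about $V=r-2M$, the equations for $U$ and for the perturbation $\gamma'$ of $\gamma$ read
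\begin{gather}
  \d_r(r^4\d_rU_A)=-r^2D^B\d_r\gamma'_{AB},\\
  r\d_r(r\d_u\gamma'_{AB})-\tfrac12\d_r\big(r(r-2M)\d_r\gamma'_{AB}\big)
  +\d_r\big(r^2D_{\langle A}U_{B\rangle}\big)=0 .
\end{gather}
The coefficient of $r^{-2}$ shows that, for $M=0$, $\dot E_3$ is a nonzero multiple of
$D_{\langle A}J_{B\rangle}$. For $n\geq3$ the term $E_nr^{-n}$ contributes
$\frac{n}{(n-2)(n+1)}\,r^{-n-1}D^BE_{n\,AB}$ to $U_A$. On harmonics of degree $\ell$ we have
$D_{\langle A}D^CE_{B\rangle C}=-\frac12(\ell-1)(\ell+2)E_{AB}$. So the coefficient of $r^{-n}$ gives
\begin{equation}
  \dot E_{n+1}=\frac{n-1}2\left[\frac{(\ell-1)(\ell+2)}{(n-2)(n+1)}-1\right]E_n
  +\frac{(n-1)^2}{n}\,M E_{n-1},\qquad E_2=0 .
\end{equation}
Now put $\ell=3$ and $n=3,4$.
\end{proof}

\begin{Lemma}\label{lemma:uniform}
Suppose that all nonzero members of a finite-dimensional space of forms on $\cH$ have infinite rank.
Then for every $p$ there is a finite-dimensional $Z\subset\cH$ such that none of them vanishes on a
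subspace of $Z$ of codimension at most $p$. The same holds for any larger $Z$.
\end{Lemma}

\begin{proof}
For given $Z$, the forms of unit norm which vanish on such a subspace make up a compact set, because
Grassmannians are compact. These sets decrease as $Z$ grows and have empty intersection. So one of
them is empty.
\end{proof}

\begin{Lemma}\label{lemma:zero}
Let $T:\R^n\to\R^d$ be a homogeneous cubic map such that no $\la T$ with $\la\neq0$ vanishes on a
subspace of codimension at most $p=2d+21$. Let $P:\R^n\to\R^{10}$ be quadratic. Let $R(q)$ be a
$d\times n$ matrix which is smooth and homogeneous of degree one on an open cone containing
$P(\R^n\setminus0)$. Then $G(z)=T(z)+R(P(z))z$ has a zero $z_0\neq0$ at which $dG$ is onto.
\end{Lemma}

\begin{proof}
Let $f$ be any polynomial with leading part $\la T$, $\la\neq0$. Its critical set is a finite union of
manifolds. Vector fields $v,v'$ tangent to one of them lie in the kernel of the Hessian of $f$.
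Differentiating $\mathrm{Hess}f(v,v')=0$ along a third tangent vector $v''$ gives $\la T(v,v',v'')=0$.
So $\la T$ vanishes on the tangent space, and the critical set has dimension less than $n-p$.

If $dG(z)$ is not onto, then $z$ is a critical point of $f=\la T+\mu P+l$ for some $\la\neq0$, some
$\mu$, and the linear form $l=\la R(P(z))$. The triples $(\la,\mu,\la R(q))$ form a set of Hausdorff
dimension at most $d+20$. The set of all $(z,\la,\mu,l)$ with $\la\neq0$ and $df(z)=0$ is
semialgebraic. We split it into finitely many manifolds on which the projection to $(\la,\mu,l)$ has
constant rank. The fibres have dimension less than $n-p$. Hence the cone of points where $dG$ is not
onto has Hausdorff dimension less than $n-p+d+20=n-d-1$.

Almost every subspace of dimension $d+1$ therefore contains no such point. The map $G$ is odd, so by
the Borsuk--Ulam theorem it has a zero on the unit sphere of this subspace.
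\end{proof}

\end{document}
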